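\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\ad}{\operatorname{ad}}

\title[Nonexistence of polynomial integrals for non-Kerr metrics]{Nonexistence of polynomial integrals of any degree for non-Kerr stationary axially symmetric vacuum metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract:} We prove that the Kerr metrics are the only asymptotically flat, stationary, axially symmetric vacuum metrics that have a nontrivial integral polynomial in momenta. The integral may be local, may have any degree, and need not commute with the Killing fields. In particular, the Zipoy-Voorhees metric has no such integral for any $\delta\ne0,\pm1$. For this family we exclude meromorphic integrals as well.

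\section{Introduction and the results}

This paper is about Ricci-flat metrics in the Weyl-Papapetrou form
\begin{equation}\label{g}
g=-f\,(dt-\omega\,d\phi)^2+f^{-1}\bigl(e^{2\gamma}(d\rho^2+dz^2)+\rho^2d\phi^2\bigr),
\end{equation}
where $f>0$, $\omega$ and $\gamma$ depend on $\rho,z$. We regard $(\rho,z,\phi)$ as cylindrical coordinates in Euclidean $\R^3$ and put $r=\sqrt{\rho^2+z^2}$. Define the twist potential $\chi$ by $\omega_\rho=-\rho f^{-2}\chi_z$, $\omega_z=\rho f^{-2}\chi_\rho$. The vacuum equations reduce to the Ernst equation \cite{Ernst,Exact}
\begin{equation}\label{ernst}
(1-|\xi|^2)\,\Delta\xi=-2\bar\xi\;\nabla\xi\cdot\nabla\xi,\qquad \xi=\frac{1-f-i\chi}{1+f+i\chi},
\end{equation}
and a quadrature for $\gamma$. We call \eqref{g} an {\it asymptotically flat end\/} if $f,\omega,\gamma,\chi$ are smooth on some domain $\{r>r_0\}\subset\R^3$, the functions $\omega$ and $\gamma$ vanish on the axis $\rho=0$, and
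$$
\xi=m/r+o(1/r),\qquad \nabla\xi=O(1/r^2),\qquad m\in\R .
$$
The mass $m$ may have either sign or be zero. The {\it Kerr metrics\/} are the ends for which $\xi=m/(z-z_0-ia)$ on the upper half of the axis, with real $m,a,z_0$. They include the Schwarzschild metric ($a=0$) and the flat metric ($m=0$). Another example is the Zipoy-Voorhees family \cite{Zipoy,Voorhees} with parameter $\delta\in\R$:
\begin{equation}\label{zv}
f=\Bigl(\frac{x-1}{x+1}\Bigr)^{\delta},\quad e^{2\gamma}=\Bigl(\frac{x^2-1}{x^2-y^2}\Bigr)^{\delta^2},\quad\omega=0,\quad
\rho^2=(x^2-1)(1-y^2),\quad z=xy .
\end{equation}

Let $H=\frac12g^{ij}p_ip_j$. Unless stated otherwise, an {\it integral\/} is a polynomial in momenta with smooth coefficients that Poisson-commutes with $H$. Its homogeneous parts are Killing tensors. We call an integral {\it invariant\/} if it does not depend on $t$ and $\phi$, and {\it trivial\/} if it is a polynomial in $H,p_t,p_\phi$ with constant coefficients. Every Kerr metric has a nontrivial invariant integral, namely Carter's quadratic integral \cite{Carter}.

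Numerical experiments of Brink \cite{Brink} suggested that other metrics \eqref{g} might have integrals of higher degree. For \eqref{zv} with $\delta=2$, Kruglikov and Matveev \cite{KM} excluded an additional invariant integral of degree $\le6$ by computer algebra. Vollmer \cite{V2} raised the degree to $11$, and treated one Tomimatsu-Sato metric up to degree $7$. Lukes-Gerakopoulos \cite{LG} observed chaotic geodesics of \eqref{zv} numerically. Maciejewski, Przybylska and Stachowiak \cite{MPS} used differential Galois theory to exclude an additional meromorphic integral for $\delta=2$, also on the individual levels of $H$. They report nonintegrability for $\delta=1/2$ too, and note that their algorithm must be run separately for each rational $\delta$.

For general static metrics \eqref{g}, quadratic integrals were studied by Kokkinos \cite{Kok} and cubic ones by Vollmer \cite{V1}; see also \cite{MW}. Markakis \cite{Mar} treated the Newtonian analogue in degrees $2$ and $4$. He presented his results as evidence for the conjecture that a stationary axially symmetric vacuum spacetime is integrable only if it belongs to the Kerr class. We prove this conjecture for asymptotically flat metrics and polynomial integrals.

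\begin{theorem}\label{T1}
Let $(M,g)$ be a connected real-analytic spacetime that contains an asymptotically flat vacuum end \eqref{g}, and let $\partial_t,\partial_\phi$ extend to Killing fields on $M$. Suppose that the end is not a Kerr metric. Then on every connected open set $U\subset M$, every integral polynomial in momenta is a polynomial in $H,p_t,p_\phi$ with constant coefficients.
\end{theorem}

The theorem applies, for instance, to all non-Kerr members of the Zipoy-Voorhees, Tomimatsu-Sato and Manko-Novikov families. For the first family we prove more. Let $N\subset\C^2$ be the set where $(x^2-1)(y^2-1)(x^2-y^2)\ne0$. Let $\tilde N$ be the smallest connected covering of $N$ on which the functions $f$ and $e^{2\gamma}$ in \eqref{zv} are single-valued. For integer $\delta$ we have $\tilde N=N$.

\begin{theorem}\label{T2}
Let $g$ be the Zipoy-Voorhees metric with real $\delta\ne0,\pm1$.
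\begin{enumerate}
\item[(a)] On every connected open set $U\subset\R^4(x,y,\phi,t)$ with $(x,y)\in N$, every integral polynomial in momenta is trivial.
\item[(b)] Every meromorphic function on $T^*\tilde N\times\C^2(p_t,p_\phi)$ that Poisson-commutes with $H$ is functionally dependent on $H,p_t,p_\phi$.
\end{enumerate}
\end{theorem}

The excluded values of $\delta$ give the flat and the Schwarzschild metrics, so the range of $\delta$ is sharp. The proofs need no computer, because the calculation in them does not depend on the degree of the integral.

\section{Nonexistence of the integrals}

\subsection{The idea of the proof}\label{idea}

We continue an integral to complex values of $u=z+i\rho$ and $v=z-i\rho$, fix $u$, and let $v$ go twice around infinity (\S\ref{complex}). Averaging the geodesic equations over this loop gives a formal Hamiltonian $W$ with one degree of freedom. It is a power series in $1/p_u$, and the integral becomes a series that commutes with $W$ and has a pole at $p_u=\infty$ (\S\ref{averaging}).

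This alone is no obstruction, since $1/W$ is such a series. But $W$ depends on the values of $H,p_t,p_\phi$, and in two limits of these values further zeros of $W$ approach $p_u=\infty$. A polynomial integral has no poles at those zeros. This forces the critical values of $W$ to be independent of $u$; we prove an algebraic form of this statement in \S\ref{algebra}. The first three coefficients of $W$ then give ordinary differential equations for the asymptotics of $\xi$, and only the Kerr metrics satisfy them (\S\ref{details}). Integrals that depend on $t,\phi$ are treated in \S\ref{noninv}, and Theorem \ref{T2} is proved in \S\ref{ZV}.

Several ingredients are classical. The use of complex loops to obstruct integrals goes back to Ziglin \cite{Zig}. That the leading coefficient of an integral depends only on $u$ is the observation of Birkhoff and Kolokoltsov \cite{Kol}. The averaging is the usual Lie series method.

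As in \cite{KM}, we also use that the Killing equation has finite type \cite{Wolf}. This means that homogeneous integrals of a given degree correspond to parallel sections of a linear connection on a bundle of finite rank, whose coefficients are polynomials in $g$, $g^{-1}$ and the derivatives of $g$. Hence these integrals form a finite-dimensional space. For an analytic metric they are analytic, and they continue along every real or complex path on which the metric stays analytic and nondegenerate. In particular, it suffices to prove Theorem \ref{T1} for open subsets of the end, and we may increase $r_0$ at will.

\subsection{Passing to the complex domain}\label{complex}

Put $\eta=\bar\xi$ and $\Omega=2i\omega$. In the coordinates $u,v$ the standard formulas \cite{Exact} for the metric coefficients read
\begin{equation}\label{quad}
\begin{gathered}
\frac1f=\frac{(1+\xi)(1+\eta)}{1-\xi\eta},\qquad
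\gamma_u=\frac{(u-v)\,\xi_u\eta_u}{(1-\xi\eta)^2},\\
\Omega_u=(u-v)\,\frac{(1+\xi)^2\eta_u-(1+\eta)^2\xi_u}{(1-\xi\eta)^2},
\end{gathered}
\end{equation}
together with the formulas obtained by interchanging $u$ and $v$. Since $\gamma$ and $\Omega$ vanish on the axis, $\xi$ determines the metric. The next lemma is a version of well-known facts on multipole expansions, cf.\ \cite{BS}.

\begin{lemma}\label{kelvin}
For large $r$ we have $\xi=r^{-1}\Xi(z/r^2,1/r^2)$, where $\Xi$ is a convergent power series with $\Xi(0,0)=m$. The function
$$h(u)=u^{-1/2}\,\Xi\bigl(\tfrac1{2u},0\bigr)$$
determines $\xi$.
\end{lemma}

\begin{proof}
Regard $\Xi=r\xi$ as a function of the inverted point $\mathbf y=\mathbf x/r^2\in\R^3$. Then \eqref{ernst} becomes
\begin{equation}\label{inv}
\Delta\Xi=-2\bar\Xi\;\frac{\Xi^2+2\Xi\,\mathbf y\cdot\nabla\Xi+|\mathbf y|^2\,\nabla\Xi\cdot\nabla\Xi}{1-|\mathbf y|^2|\Xi|^2}.
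\end{equation}
Both $\Xi$ and $|\mathbf y||\nabla\Xi|$ are bounded, and so is the right-hand side. Therefore \eqref{inv} holds across $\mathbf y=0$ in the sense of distributions. By elliptic regularity $\Xi$ is $C^{1,\alpha}$ and then smooth. As a solution of an analytic elliptic system it is analytic \cite{Morrey}. Being axially symmetric, it is a power series in $y_3=z/r^2$ and $|\mathbf y|^2=1/r^2$.

Suppose that two solutions agree in degrees $<n$ in $\mathbf y$. By \eqref{inv}, the degree $n$ part of their difference is harmonic. So it equals $c|\mathbf y|^nP_n(y_3/|\mathbf y|)$, where $P_n$ is the Legendre polynomial. If $c\neq0$, this polynomial in $y_3$ and $|\mathbf y|^2$ contains the monomial $y_3^n$. Hence $c=0$ when the two solutions have the same $h$.
\end{proof}

Let $\sigma=1/r$ and let $\vartheta$ be the polar angle, so that $u=e^{i\vartheta}/\sigma$ and $v=e^{-i\vartheta}/\sigma$. For large $r_0$ the functions $\xi=\sigma\,\Xi(\sigma\cos\vartheta,\sigma^2)$ and $\eta$ are holomorphic and small on
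$$
\cD=\{(\sigma,\vartheta)\in\C\times(\C/2\pi\mathbb Z):\ |\sigma|e^{|\operatorname{Im}\vartheta|}<1/r_0\}.
$$
We have $\xi,\eta=O(\sigma)$ and $\xi_\vartheta,\eta_\vartheta=O(\sigma^2)$. So by \eqref{quad} the closed forms $d\gamma$, $d\Omega$ are holomorphic on $\cD$, including $\sigma=0$, and $\gamma_\vartheta=O(\sigma^2)$. The domain $\cD$ retracts onto a real meridian circle, on which $\gamma$ and $\Omega$ are single-valued. Hence $\gamma$ and $\Omega$ are holomorphic on $\cD$. They are even in $\vartheta$ and vanish where $\sin\vartheta=0$. It follows that $\gamma=O(\sigma^2)$, and that $g$ is analytic in Cartesian coordinates on the whole end $\R\times\{r>r_0\}$. The end is simply connected, so every local integral extends to it.

Next we reduce the geodesic equations. Put $E=-p_t$, $L=p_\phi$ and $\mu=-2H$. Then
\begin{equation}\label{Lambda}
4p_up_v=\Lambda:=e^{2\gamma}\Bigl(\frac{E^2}{f^2}-\frac{\mu}{f}-\frac{(2iL-\Omega E)^2}{(v-u)^2}\Bigr).
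\end{equation}
Let $J$ be a real polynomial in momenta that does not depend on $t,\phi$. Off the axis it can be written uniquely as
\begin{equation}\label{form}
J=A_0+\sum_{j\ge1}\bigl(A_j\,(2p_u)^j+\bar A_j\,(2p_v)^j\bigr),
\end{equation}
where the $A_j$ are polynomials in $E,L,\mu$ with coefficients depending on $u,v$. With $p=2p_u$ this is the Laurent polynomial $J=\sum A_jp^j$, where $A_{-j}=\Lambda^j\bar A_j$.

Use $v$ as the parameter along complex geodesics, and from now on write $\{F,G\}=F_uG_p-F_pG_u$. Hamilton's equations for the constraint $p_v-\Lambda/(4p_u)=0$ give
\begin{gather}
\frac{dJ}{dv}=J_v+\{\Lambda/p,J\}=\sum_j\bigl(\partial_vA_j+\Lambda\,\partial_uA_{j+2}+(j+2)\Lambda_uA_{j+2}\bigr)p^j,\label{rec}\\
\frac{dt}{dv}=\frac{\Lambda_E}{2p},\qquad \frac{d\phi}{dv}=-\frac{\Lambda_L}{2p}.\label{tphi}
\end{gather}
With $\sigma$ as the parameter and $p_r=\sqrt{\Lambda-\sigma^2p_\vartheta^2}$, the equations are
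\begin{equation}\label{scat}
\frac{d\vartheta}{d\sigma}=-\frac{p_\vartheta}{p_r},\qquad
\frac{dp_\vartheta}{d\sigma}=-\frac{\Lambda_\vartheta}{2\sigma^2p_r},\qquad
\frac{dt}{d\sigma}=-\frac{\Lambda_E}{2\sigma^2p_r}.
\end{equation}
Off the axis we have
\begin{equation}\label{far}
\Lambda=E^2-\mu+2m(2E^2-\mu)\,\sigma+O(\sigma^2).
\end{equation}
So for $E^2\ne\mu$ and $\sin\vartheta\neq0$, the first two equations in \eqref{scat} are holomorphic at $\sigma=0$.

\begin{lemma}\label{single}
The coefficients of an invariant integral extend to single-valued holomorphic functions on $\cD_+=\{(\sigma,\vartheta)\in\cD:\sigma\ne0,\ \operatorname{Im}\vartheta>0\}$.
\end{lemma}

\begin{proof}
The metric is holomorphic and nondegenerate over $\cD_+$, so the integral continues along all paths there. The group $\pi_1(\cD_+)=\mathbb Z^2$ is generated by the loop $\vartheta\to\vartheta+2\pi$ and a loop around $\sigma=0$.

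The integral is analytic on the whole real end. Restrict it to a full meridian plane, with $\rho$ taking both signs. The momentum normal to this plane is $L/\rho$. So the coefficients of the integral are analytic functions on the real meridian circle, divided by powers of $\rho$. They are therefore single-valued along the first loop when $\operatorname{Im}\vartheta>0$ is small.

Solutions $\vartheta(\sigma),p_\vartheta(\sigma)$ of \eqref{scat} with initial data at $\sigma=0$ are holomorphic in a disc. Over a small circle $|\sigma|=\mathrm{const}$ they give closed curves in the reduced phase space, whose projections are homotopic to the second loop. The integral is constant along each curve. As the initial data and $E,L,\mu$ vary, the curves fill an open set. Hence the second loop does not change the integral either.
\end{proof}

The domain $\cD_+$ is a double covering of $\{r_0<|u|<|v|\}$. Let $u$ range over a small disc, put $v=s^2$ and $r=s\sqrt u$, and let $s\to\infty$. By Lemma \ref{kelvin}, $\xi$ and $\eta$ are odd in $s$, and
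$$
\xi=h(u)/s+O(s^{-3}),\qquad \eta=k(u)/s+O(s^{-3}),
$$
where $k$ is obtained from $h$ by conjugating the coefficients. We write
$$
S=h+k,\qquad D=h-k,\qquad q=hk .
$$
The $v$-equations in \eqref{quad} give
\begin{equation}\label{exp}
\begin{gathered}
\frac1f=1+\frac Ss+\frac{2q}{s^2}+O(s^{-3}),\qquad
\gamma=\gamma_0(u)-\frac q{4s^2}+O(s^{-4}),\\
\Omega=Ds+b(u)+O(s^{-1}),
\end{gathered}
\end{equation}
and the $u$-equations give $\gamma_0'=-h'k'$ and $b'=2(kh'-hk')$. Integrating $\gamma_v$ along the ray from $v=u$ to infinity shows that $\gamma_0=O(u^{-2})$. So there is a coordinate $X=u+O(1/u)$ with $dX=e^{2\gamma_0}du$. We denote $d/dX$ by a dot. Then
\begin{equation}\label{ub}
\ddot u=2\dot h\dot k,\qquad \dot b=2T,\qquad\text{where}\quad T:=k\dot h-h\dot k .
\end{equation}
Substituting \eqref{exp} into \eqref{Lambda} and using $S^2-D^2=4q$, we get
\begin{equation}\label{Lexp}
e^{-2\gamma_0}\Lambda=E^2-\mu+(2E^2-\mu)\frac Ss+\frac32(5E^2-\mu)\frac q{s^2}+O(s^{-3}).
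\end{equation}
In particular, the period over a large circle $|s|=\mathrm{const}$ is
\begin{equation}\label{period}
\oint\Lambda\,dv=6\pi i\,(5E^2-\mu)\,w(u),\qquad w:=e^{2\gamma_0}q .
\end{equation}

\subsection{Averaging}\label{averaging}

Set $E=1$ and $\ell=2iL$. Let $\nu=e^{2\gamma_0}/p$, which is the inverse of the momentum conjugate to $X$. For $F,G$ independent of $\nu$ the bracket is
\begin{equation}\label{br}
\{F\nu^i,G\nu^j\}=(iF\dot G-j\dot FG)\,\nu^{i+j+1}.
\end{equation}
Put $\theta=s\,\partial_s$. By \eqref{rec}, an invariant integral $I$ satisfies
\begin{equation}\label{eqK}
\theta I+\{K,I\}=0,\qquad K=2s^2e^{-2\gamma_0}\Lambda\,\nu .
\end{equation}
The coefficients $A_j$ of $I$ are single-valued for large $|s|$ by Lemma \ref{single}. Descending induction on $j$ in \eqref{rec} shows that they are meromorphic at $s=\infty$. We can therefore work with formal Laurent series in $\nu$ whose coefficients are Laurent series in $1/s$ over $\cK[\ell,\mu]$. Here $\cK$ is the field of meromorphic functions on our disc.

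Let $\langle\,\cdot\,\rangle$ denote the coefficient of $s^0$, and write
$$
K=(W_1+\theta B)\,\nu,\qquad W_1=3(5-\mu)q,\qquad B=\sum_{j\le2,\ j\ne0}B_js^j .
$$
From \eqref{Lambda}, \eqref{exp} and \eqref{Lexp} we read off
\begin{equation}\label{B}
\begin{gathered}
B_2=1-\mu,\qquad B_1=2(2-\mu)S,\qquad B_{-1}=-4D\ell+\cdots,\\
B_{-2}=\ell^2-2b\ell+\cdots,\qquad B_{-4}=(u-q/4)\,\ell^2+\cdots,
\end{gathered}
\end{equation}
where the dots stand for lower powers of $\ell$. The coefficient $B_{-3}$ has degree $\le1$ in $\ell$. We use the notation
$$R[F]=3\dot F^2-F\ddot F .$$

\begin{lemma}\label{normal}
There is a series $W=W_1\nu+W_3\nu^3+W_5\nu^5+\cdots$ with $W_j\in\cK[\ell,\mu]$ that has the following properties.
\begin{enumerate}
\item[(i)] To each invariant integral $I$ corresponds a Laurent series $\tilde I$ in $\nu$ over $\cK[\ell,\mu]$ with $\{W,\tilde I\}=0$. The series $I$ and $\tilde I$ have the same lowest term in $\nu$, also after $\ell$ or $\mu$ is given a fixed value.
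\item[(ii)] For $\mu=1$, the monomials $\ell^d\nu^i$ of $W$ satisfy $3d\le i+1$, and those of $\tilde I$ satisfy $3d\le i+\mathrm{const}$.
\item[(iii)] We have
\begin{equation}\label{W3}
W_3=-2B_2\dot B_{-2}-B_1\dot B_{-1}+B_{-1}\dot B_1 .
\end{equation}
This has degree $\le1$ in $\ell$, and the coefficient of $\ell$ is $8(5-3\mu)T$.
\item[(iv)] The coefficient of $\ell^2$ in $W_5$ is $-4R[S]$ for $\mu=1$, and $-40R[S]-60R[D]$ for $\mu=5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma=O(\nu)$ and $\ad\Gamma=\{\Gamma,\cdot\,\}$. Equation \eqref{eqK} keeps its form under
$$
I\mapsto e^{\ad\Gamma}I,\qquad K\mapsto e^{\ad\Gamma}K-\sum_{n\ge0}\frac{(\ad\Gamma)^n}{(n+1)!}\,\theta\Gamma .
$$
Apply this successively with $\Gamma=\Gamma_j\nu^j$ for $j=1,3,5,\dots$. Choose $\Gamma_j$ with $\langle\Gamma_j\rangle=0$ so that the coefficient of $\nu^j$ in $K$ becomes independent of $s$. In the limit $K$ turns into an $s$-independent series $W$, and $I$ turns into $\tilde I$. The coefficient $\tilde I_j$ of $s^j$ in $\tilde I$ satisfies $j\tilde I_j+\{W,\tilde I_j\}=0$. Since $\ad W$ raises the order in $\nu$, we get $\tilde I_j=0$ for $j\ne0$. Each $\ad\Gamma$ also raises the order in $\nu$, and the construction commutes with fixing $\ell$ or $\mu$. This proves (i).

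Give $s^j\ell^d\nu^i$ the weight $2j+3d-i-1$. By \eqref{br}, weights add under the bracket. For $\mu=1$ the coefficients of $\ell^0,\ell^1,\ell^2$ in $K$ are $O(s)$, $O(s^{-1})$, $O(s^{-2})$ respectively, so $K$ contains only weights $\le0$. The same then holds for all $\Gamma$ and for $W$. The weights in $I$ are bounded above, and hence so are those in $\tilde I$. This proves (ii).

The first step has $\Gamma=B\nu$ and replaces $K$ by
$$
W_1\nu+(\ad\Gamma)\bigl((W_1+\tfrac12\theta B)\nu\bigr)+(\ad\Gamma)^2\bigl((\tfrac12W_1+\tfrac13\theta B)\nu\bigr)+O(\nu^7),
$$
where
$$
(\ad\Gamma)(F\nu)=(B\dot F-\dot BF)\nu^3,\qquad
(\ad\Gamma)^2(F\nu)=(B^2\ddot F-3B\dot B\dot F+R[B]F)\nu^5 .
$$
The second step changes the $\nu^5$ term by $\{\Gamma_3\nu^3,W_1\nu\}$, which has zero mean. Taking means and using $\langle\theta F\rangle=0$, we obtain $W_3=-\langle\dot B\,\theta B\rangle$ and
\begin{equation}\label{W5}
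W_5=\frac12\sum_{i+j+l=0}\bigl(3i\,B_i\dot B_j\dot B_l+l\,B_iB_j\ddot B_l\bigr)
+\frac12\bigl\langle B^2\ddot W_1-3B\dot B\dot W_1+R[B]W_1\bigr\rangle .
\end{equation}
Since $\dot B_2=0$, the formula for $W_3$ is \eqref{W3}. By \eqref{B} and \eqref{ub}, its $\ell$-dependent part is $\ell$ times
$$
4(1-\mu)\dot b+8(2-\mu)(S\dot D-D\dot S)=8(1-\mu)T+16(2-\mu)T .
$$
This proves (iii).

The second summand of \eqref{W5} vanishes for $\mu=5$. For $\mu=1$ it involves only $B_{\pm1}$, and so contains no $\ell^2$. In the first summand, $\ell^2$ comes only from the index triples $\{1,1,-2\}$, $\{2,-1,-1\}$ and $\{2,2,-4\}$. They contribute, in this order,
$$
-R[B_1]+16B_2R[D]-2B_2^2\,(\ddot u-\ddot q/4).
$$
By \eqref{ub} we have $\ddot u-\ddot q/4=(R[S]-R[D])/8$. For $\mu=1$ the sum is $-4R[S]$. For $\mu=5$ it is $-36R[S]-64R[D]-4(R[S]-R[D])$. This proves (iv).
\end{proof}

\subsection{An algebraic lemma}\label{algebra}

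The next lemma is what makes the degree of the integral irrelevant. It relies on Seidenberg's theorem \cite{Sei}: {\it if a derivation of the fraction field of a Noetherian domain containing $\mathbb Q$ preserves this domain, then it also preserves its integral closure.}

\begin{lemma}\label{div}
Let $\cA$ be either $\cK[\nu][[\tau]]$ or $\cK[[\nu]][[\tau]]$. Let $W\in\cA$ be divisible by $\nu$, but not by $\nu^2$ and not by $\tau$. Suppose that some $F\in\cA[1/\nu]\setminus\cA$ satisfies $\dot WF_\nu=W_\nu\dot F$. Then $W_\nu$ divides $\dot W$ in $\cA$.
\end{lemma}

\begin{proof}
In the first case let $\cB=\cK[W][[\tau]]$, and let $d$ be the degree of $W|_{\tau=0}$ in $\nu$. In the second case let $\cB=\cK[[W]][[\tau]]$, and let $d$ be the order of $W|_{\tau=0}$ in $\nu$. Then $\cA$ is a free $\cB$-module with basis $1,\nu,\dots,\nu^{d-1}$: this is clear modulo $\tau$, and it lifts order by order in $\tau$. Both rings are regular Noetherian domains, so they are integrally closed.

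Let $n\ge1$ be the order of the pole of $F$ at $\nu=0$, and put $G=W^nF\in\cA$. Then $G_0=G|_{\nu=0}$ is nonzero, and $\nu G\in W\cA$. Consider the matrix of multiplication by $G$ in the above basis, modulo $W$. All its columns except the first vanish, and its upper left entry is $G_0$. So its characteristic polynomial is $\lambda^{d-1}(\lambda-G_0)$, which has a simple root.

The characteristic polynomial of $G$ over $\cB$ is a power of the minimal polynomial, and the latter has coefficients in $\cB$. Because of the simple root, the two polynomials coincide. Thus $\cB[G]$ has the same fraction field as $\cA$, and $\cA$ is its integral closure.

The derivation $\partial=\partial_X-(\dot W/W_\nu)\,\partial_\nu$ annihilates $W$ and $F$, and hence $G$. On $\cB$ it acts by differentiating the coefficients in $\cK$. So it preserves $\cB[G]$, and by Seidenberg's theorem it preserves $\cA$. Therefore $\dot W/W_\nu=-\partial(\nu)\in\cA$.
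\end{proof}

\subsection{Details of calculations for invariant integrals}\label{details}

Suppose that the end is not flat and has a nontrivial invariant integral. We show that it is a Kerr metric. By Lemma \ref{kelvin}, the functions $h$, $k$ and $q$ are not identically zero.

Choose a real homogeneous nontrivial invariant integral $I$ of least degree, and write it in the form \eqref{form}. We claim that some $A_j$ with $j\ge1$ is not identically zero for $E=\mu=1$. Otherwise, by homogeneity, all of them vanish for $\mu=E^2$. Then \eqref{rec} shows that $A_0|_{\mu=E^2}$ is a polynomial $P(E,L)$ with constant coefficients. So $I=P+(E^2-\mu)I_1$, where $I_1$ is a nontrivial invariant integral of smaller degree. This contradiction proves the claim. By Lemma \ref{normal}(i), $\tilde I|_{\mu=1}$ has a pole at $\nu=0$.

\smallskip
{\it Step 1: the limit $\ell\to\infty$ with $\mu=1$.}
Put $\ell=\tau^{-2}$ and replace $\nu$ by $\tau\nu$. The monomial $\ell^d\nu^i$ becomes $\tau^{i-2d}\nu^i$. By Lemma \ref{normal}(ii), $\tau^{-1}W$ lies in $\cA=\cK[\nu][[\tau]]$, and the product of $\tilde I$ with a suitable power of $\tau$ lies in $\cA[1/\nu]\setminus\cA$. Only the monomials $\nu$, $\ell\nu^3$ and $\ell^2\nu^5$ survive in $\tau^{-1}W$ at $\tau=0$, and they give
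$$
W^0=12q\,\nu+16T\,\nu^3-4R[S]\,\nu^5 .
$$
Lemma \ref{div} yields $\dot W^0=VW^0_\nu$ with $V\in\cK[\nu]$. Comparing degrees and lowest terms, we find $V=(\dot q/q)\,\nu$. Hence
\begin{equation}\label{c1}
T/q^3=\mathrm{const},\qquad R[S]/q^5=\mathrm{const}.
\end{equation}

\smallskip
{\it Step 2: the limit $\mu\to5$.}
Put $\mu=5-\tau$ and $c_j=W_j/q^j$, so that $c_1=3\tau$. We claim that
\begin{equation}\label{c35}
\dot c_3=0,\qquad \dot c_5=c_3\,\partial_\tau\dot c_3\qquad\text{at }\tau=0 .
\end{equation}
These identities are polynomial in $\ell$. So we may fix $\ell\in\C$ outside a finite set, in such a way that $\tilde I$ still has a pole at $\nu=0$. If $W$ vanishes at $\tau=0$, then \eqref{c35} is obvious. Otherwise Lemma \ref{div} applies with $\cA=\cK[[\nu]][[\tau]]$. It shows that $W_\nu$ divides $\dot W-(\dot q/q)\,\nu W_\nu$. With $\hat\nu=q\nu$ this reads
$$
\dot c_3\hat\nu^3+\dot c_5\hat\nu^5+\cdots=(V_3\hat\nu^3+V_5\hat\nu^5+\cdots)(3\tau+3c_3\hat\nu^2+\cdots),\qquad V_j\in\cK[[\tau]].
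$$
Thus $\dot c_3=3\tau V_3$ and $\dot c_5=3\tau V_5+3c_3V_3$, and \eqref{c35} follows.

By Lemma \ref{normal}(iii) and \eqref{c1}, $c_3$ has degree $\le1$ in $\ell$ and $\dot c_3$ does not depend on $\ell$. So by \eqref{c35}, $\dot c_5|_{\tau=0}$ contains no $\ell^2$. Together with Lemma \ref{normal}(iv) and \eqref{c1}, this gives the first of the relations
\begin{equation}\label{c2}
R[D]/q^5=\mathrm{const},\qquad W_3|_{\mu=5,\,\ell=0}\big/q^3=\mathrm{const}.
\end{equation}
The second one is part of \eqref{c35}.

\smallskip
{\it Step 3: separating $h$ and $k$.}
We have $R[h]+R[k]=\frac12(R[S]+R[D])$. Direct expansion also gives
$$
\frac{R[h]}{h^2}+\frac{R[k]}{k^2}=\frac{R[S]-R[D]}{2q}+\frac{3T^2}{q^2},\qquad
\frac{R[h]}{h^2}-\frac{R[k]}{k^2}=-q^2\frac{d}{dX}\Bigl(\frac T{q^3}\Bigr).
$$
By \eqref{c1} and \eqref{c2}, there is therefore a constant $c$ such that
\begin{equation}\label{c3}
R[h]=c\,h^2q^4,\qquad R[k]=c\,k^2q^4,\qquad c\,(h/k+k/h)=\mathrm{const}.
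\end{equation}

\smallskip
{\it Step 4: the constant $c$ is zero.}
Suppose that $c\ne0$. Then $h/k$ is constant, and $R[h]$ is a nonzero constant multiple of $h^{10}$. Let the leading term of $h$ at infinity be proportional to $X^{-j-1/2}$. We have $R[X^{-j-1/2}]=j(2j+1)X^{-2j-3}$, whereas $h^{10}$ has order $X^{-10j-5}$. This is impossible for $j\ge1$. So $j=0$, that is, $m\ne0$. Since $m$ is real, $h=k$. The function $\bar\xi$ also solves \eqref{ernst}, so Lemma \ref{kelvin} gives $\xi=\bar\xi$. Thus the metric is static.

Now $\Omega=0$ and $1/f=e^{2\psi}$, where $\psi=\operatorname{artanh}\xi$ satisfies
$$2(v-u)\psi_{uv}+\psi_u-\psi_v=0,\qquad \gamma_v=(v-u)\psi_v^2 .$$
Write $\psi=h/s+h_1/s^3+O(s^{-5})$ and $h_1=\beta+uh/2$. The first equation gives $\dot\beta=-h\dot u/4$. For $\mu=5$ and $\ell=0$, the function $e^{-2\gamma_0}\Lambda$ is the product of
\begin{align*}
e^{2(\gamma-\gamma_0)}&=1-\frac{h^2}{2s^2}+\frac{h^4-12hh_1+2uh^2}{8s^4}+O(s^{-6}),\\
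e^{4\psi}-5e^{2\psi}&=-4-\frac{6h}s-\frac{2h^2}{s^2}+\frac{4h^3-6h_1}{s^3}+\frac{\frac{22}3h^4-4hh_1}{s^4}+O(s^{-5}).
\end{align*}
Multiplying out, we get
$$
B_2=-4,\quad B_1=-12h,\quad B_{-1}=-14h^3+12\beta+6uh,\quad B_{-2}=-\tfrac{47}6h^4-2h\beta .
$$
Then \eqref{W3} gives $W_3=-40\bigl(\frac{44}3h^3\dot h+4\beta\dot h-h^2\dot u\bigr)$. By \eqref{c2} there is a constant $C$ such that
$$
\tfrac{44}3h^3+4\beta-h^2\dot u/\dot h=Ch^6/\dot h .
$$
Differentiate this, use $\dot\beta=-h\dot u/4$ and $\ddot u=2\dot h^2$, and multiply by $\dot h^2/h$:
$$
42h\dot h^3-\dot u\,R[h]=Ch^4\bigl(3\dot h^2+R[h]\bigr).
$$
Put $Y=\dot h/h^3\not\equiv0$. Since $R[h]=ch^{10}$, we have $\dot Y=-ch^6$, and the last equation becomes
$$
42Y^3-c\dot u=C(3Y^2+ch^4).
$$
One more differentiation gives $-128\,ch^6Y^2=-2C\,ch^6Y$. Hence $Y=C/64$ is constant, which contradicts $\dot Y=-ch^6\ne0$. So $c=0$.

\smallskip
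{\it Step 5: identification of the metric.}
The second derivative of $h^{-2}$ with respect to $X$ is $2R[h]/h^4$, and this now vanishes. The same holds for $k$. So $h^{-2}$ and $k^{-2}$ are affine functions of $X$. Comparing with the expansions at infinity, we get $m\ne0$ and
$$
h=m\,(X-X_0)^{-1/2},\qquad k=m\,(X-\bar X_0)^{-1/2},
$$
where $X_0$ is defined by $\xi=m/z+mX_0/z^2+O(z^{-3})$ on the upper half of the axis. The conditions $\ddot u=2\dot h\dot k$ and $u=X+O(1/X)$ then determine $u(X)$, and hence $h(u)$. By Lemma \ref{kelvin}, for given $m$ and $X_0$ there is at most one end with a nontrivial invariant integral. The Kerr metric with mass $m$ and $z_0+ia=X_0$ is such an end, because of Carter's integral. So our metric is this Kerr metric.

\subsection{Integrals that depend on $t$ and $\phi$}\label{noninv}

Let the end be non-Kerr. By \S\ref{details}, all its invariant integrals are trivial. The commuting operators $\partial_t,\partial_\phi$ act on the finite-dimensional space of complex homogeneous integrals of a given degree on the end.

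Let $I=e^{\alpha_1t+\alpha_2\phi}J$ be a common eigenvector, with $J$ independent of $t,\phi$. Let $I^*$ be its image under the isometry $(t,\phi)\mapsto(-t,-\phi)$. Then $II^*$ is a nonzero invariant integral, so it is trivial. For generic $E,L,\mu$ the Laurent polynomial $J$ therefore divides a nonzero constant, and so it is a monomial $Ap^j$. By \eqref{rec} and \eqref{tphi}, the coefficient of $p^{j-1}$ in $dI/dv=0$ gives $\alpha_1\Lambda_E=\alpha_2\Lambda_L$. The quadratic form in $E,L$ in \eqref{Lambda} is nondegenerate, so $\alpha_1=\alpha_2=0$.

Thus both operators are nilpotent. Since $\exp(2\pi\partial_\phi)$ is the identity, $\partial_\phi$ acts as zero. It remains to show that $\partial_t$ does too. If it does not, there is a real integral $I=J+tP$, where $J$ is independent of $t,\phi$ and $P\ne0$ is trivial. Then
\begin{equation}\label{coh}
J_v+\{\Lambda/p,J\}=-P\Lambda_E/(2p).
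\end{equation}
The part of $J$ that is even in $p$ solves the homogeneous equation, so we may assume that $J$ is odd. Continuation along a loop in $\cD_+$ changes $J$ by an invariant integral. This integral is both trivial and odd in $p$, so it vanishes. Hence $J$ is single-valued on $\cD_+$.

It follows that $t$ has zero increment along the closed curves used in the proof of Lemma \ref{single}. By \eqref{scat} and \eqref{far}, this increment is
$$-2\pi i\,mE\,(2E^2-3\mu)(E^2-\mu)^{-3/2}.$$
So $m=0$. Since the metric is not flat, the function $w$ in \eqref{period} has the form $w=w_0u^{-2j-1}(1+O(1/u))$ with $w_0\ne0$ and $j\ge1$.

Fix real $E,L,\mu$ with $E^2>\mu$ and $EP\ne0$. Write $J=\sum_{|i|\le n}A_ip^i$, with $n$ odd and $A_n\ne0$. By \eqref{rec} and \eqref{coh}, $A_n$ depends only on $u$. Integrating the coefficient of $p^{n-2}$ in \eqref{coh} over the loop in \eqref{period} gives
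\begin{equation}\label{An}
(5E^2-\mu)(wA_n'+nw'A_n)=\begin{cases}0,&n\ge3,\\-5EPw,&n=1.\end{cases}
\end{equation}

Let $n\ge3$. Then $A_n$ is a nonzero multiple of $w^{-n}$, so it grows at least like $r^{3n}$. To get an upper bound, take a far point on a fixed real ray off the axis, and the $2n+1$ geodesics through it with $p_r>0$ and $p_\vartheta=0,1,\dots,2n$. Follow them back to a fixed large radius. By \eqref{scat}, they arrive in a fixed compact subset of the reduced phase space, and $t$ changes by $O(r)$ on the way. Hence $J=O(r)$ at the $2n+1$ corresponding values of $p=e^{-i\vartheta}(p_r-ip_\vartheta/r)$. These values are bounded and at least $1/r$ apart. Lagrange interpolation for the polynomial $p^nJ$ gives $A_n=O(r^{2n+1})$. This contradicts $3n>2n+1$.

Let $n=1$. Then \eqref{An} gives, with a constant $C_1$,
$$
A_1=\frac{C_1}{w}+\frac{5EP}{2j(5E^2-\mu)}\,u+O(1).
$$
At real points the coefficient of $1/p$ in \eqref{coh} reads $2\operatorname{Re}\partial_u(\Lambda A_1)=-P\Lambda_E/2$. Along real rays off the axis we have $\Lambda\to E^2-\mu$, $r\Lambda_u\to0$ and $\Lambda_E\to2E$. If $C_1\ne0$, the left-hand side is unbounded along some ray. So $C_1=0$, and in the limit we get $5(E^2-\mu)=-j(5E^2-\mu)$. This is impossible for $E^2>\mu$. Theorem \ref{T1} is proved. \qed

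\subsection{The Zipoy-Voorhees metrics}\label{ZV}

The region $x>1$, $|y|\le1$ of \eqref{zv} contains an asymptotically flat end. On the upper half of its axis
$$
\xi=\tanh\bigl(\delta\operatorname{artanh}(1/z)\bigr)=\frac\delta z+\frac{\delta-\delta^3}{3z^3}+O(z^{-5}).
$$
So it is a Kerr metric only for $\delta=0,\pm1$, and Theorem \ref{T1} gives Theorem \ref{T2}(a) in this region. An integral defined in another region can be continued to this one along a path in $N$. The functions $f$ and $e^{2\gamma}$ may arrive multiplied by nonzero constants. After a complex rescaling of $t$ and $\phi$, this only multiplies $g$ by a constant. This proves (a).

To prove (b), suppose that $I$ is a meromorphic integral independent of $H,p_t,p_\phi$. Multiply all momenta by $\tau$ and expand $I$ in a Laurent series at $\tau=0$. The coefficients are meromorphic integrals that are rational in momenta. At least one of them is independent of $H,p_t,p_\phi$, so we may assume that $I$ itself is rational in momenta.

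Pull everything back by the local biholomorphism
$$
x=\frac12\Bigl(\alpha\zeta+\frac1{\alpha\zeta}\Bigr),\qquad y=\frac12\Bigl(\frac\alpha\zeta+\frac\zeta\alpha\Bigr),
$$
under which $u=\frac12(\alpha^2+\alpha^{-2})$ and $v=\frac12(\zeta^2+\zeta^{-2})$. For generic $E,L,\mu$, the restriction of $I$ to the level \eqref{Lambda} is nonconstant and rational in $p$. Expand it at $p=\infty$ as $\sum_{j\le n}A_jp^j$ with $A_n\ne0$. After subtracting a constant, we may assume that $n\ne0$ or that $A_0$ is nonconstant. By \eqref{rec}, $A_n$ does not depend on $\zeta$.

Fix a generic $\alpha$, and take a large and a small circle in the $\zeta$-plane, joined by a path. The functions $f$ and $e^{2\gamma}$ are single-valued along both circles, and hence so is $A_{n-2}$. Let $\Pi_\infty$ and $\Pi_0$ be the integrals of $\Lambda\,dv$ over the two circles. Integrating the coefficient of $p^{n-2}$ in \eqref{rec} gives
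\begin{equation}\label{two}
\Pi A_n'+n\,\Pi'A_n=0\qquad\text{for }\Pi=\Pi_\infty\text{ and }\Pi=\Pi_0 .
\end{equation}

Letting $\zeta\to\infty$ in \eqref{zv}, we find $q=2\delta^2/\alpha^2$ and $e^{2\gamma_0}=\bigl(\alpha^4/(\alpha^4-1)\bigr)^{\delta^2}$. Formula \eqref{period} extends to generic $\alpha$ by analytic continuation. A change of the branches of $f$ and $e^{2\gamma}$ only rescales $E^2$, $\mu$ and $\Lambda$ by nonzero constants. The involution $(\alpha,\zeta)\mapsto(1/\alpha,1/\zeta)$ fixes $x,y,u,v$ and interchanges large and small circles. Therefore
$$
\Pi_\infty=C_\infty\,\alpha^{4\delta^2-2}(\alpha^4-1)^{-\delta^2},\qquad
\Pi_0=C_0\,\alpha^{2}(\alpha^4-1)^{-\delta^2},
$$
where the constants $C_\infty,C_0$ are nonzero for $\delta\ne0$ and generic $E,\mu$.

If $n=0$, then \eqref{two} makes $A_0$ constant, which we excluded. If $n\ne0$, it makes the ratio $\Pi_\infty/\Pi_0$ constant. This ratio is proportional to $\alpha^{4\delta^2-4}$, so $\delta=\pm1$, contrary to the assumption. Theorem \ref{T2} is proved. \qed

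\section{Conclusion}

Among asymptotically flat, stationary, axially symmetric vacuum metrics, one nontrivial Killing tensor of any valence characterizes the Kerr family. The proof uses only a neighbourhood of spatial infinity, and assumes nothing about horizons, singularities or sources. It also covers integrals that are power series in momenta, because each homogeneous part of such a series is an integral. In particular, the computer searches of \cite{KM,V2} for the Zipoy-Voorhees and Tomimatsu-Sato metrics cannot succeed in any degree.

Three questions are not settled here. First, we exclude integrals rational in momenta only for the Zipoy-Voorhees family, and only if they are globally meromorphic. The proof of Theorem \ref{T1} does not extend directly, because Lemma \ref{div} needs an integral without poles at the other zeros of $W$. Second, we use the levels $\mu=E^2$ and $\mu=5E^2$, so we obtain no information on integrals that exist only for null geodesics, that is, on conformal Killing tensors. Third, we do not treat metrics that are not asymptotically flat.

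\end{document}
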